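# Commitment Against Corrupt Majorities: Expected Constant-Round Broadcast Without Trusted Setup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Byzantine broadcast among $n$ parties, up to $t$ of them corrupt, who have only private channels and a bulletin board of self-generated signature keys. Once $t\ge 0.51n$, the known protocols in this model take $\Omega(n)$ rounds. Faster ones need a trusted setup, or a reference string together with time-lock puzzles. We give a protocol that needs neither and ends in $O((n/(n-t))^2)$ expected rounds, a constant whenever a constant fraction of the parties is honest. One-way functions suffice against static corruptions, and sub-exponentially secure commitments suffice against adaptive ones. The idea is to treat the manipulation of a leader election as a front-running attack. A commit-reveal lottery forces the attacker to enter blindly, and each time he blocks the reveal he loses $n-t$ of his parties for good.

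**Keywords:** Byzantine broadcast, dishonest majority, round complexity, trusted setup, commit-reveal

## 1 Introduction

Parties who can only talk in pairs often need to agree on what one of them said. With digital signatures this is possible however many of them are corrupt, but a deterministic protocol tolerating $t$ corruptions needs $t+1$ rounds (Dolev and Strong, 1983). Randomized protocols are faster because they draw a leader by lot. If most parties are honest, they can run the lottery themselves. If most are corrupt, existing fast protocols rely on randomness supplied from outside.

To see the difficulty, suppose that everyone announces a number and that the sum selects the leader. An attacker waits for the honest numbers and then chooses his own. This is front-running in the sense of Canidio and Danos (2023), since his message is profitable only because he saw those of his victims. They show that a commitment tied to its sender's address reduces such an attacker to a blind guess, plus the option of not revealing. The attack stops when this option is worth less than it costs.

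In our example the option is cheap. One corrupt party can withhold its number and spoil the draw. Even if that party is then excluded, the attacker can spoil $t$ draws, and we are back to a linear number of rounds.

In this paper we raise the price of the option. Let $h=n-t$. Each committed number is split into shares, so that the corrupt parties cannot read it but it is recovered unless $h$ holders withhold their shares. Those who withhold are expelled. The attacker can therefore spoil at most $t/h$ draws. The main work is to run this lottery without a broadcast channel, when honest parties disagree on who has committed and who has been expelled.

The result is a broadcast protocol with $O((n/h)^2)$ expected rounds and no trusted setup (Propositions 1 and 2). For example, it ends in constant expected time when 99% of the parties are corrupt.

**Prior work.** Feldman and Micali (1997) achieve constant expected rounds for $t<n/3$, and Katz and Koo (2009) do so for $t<n/2$ with signatures. Garay, Katz, Koo and Ostrovsky (2007) take up the case of a corrupt majority. They obtain $O(k^2)$ expected rounds for $t=n/2+k$, which Fitzi and Nielsen (2009) improve to $O(k)$. This is still linear at $t=0.51n$. To our knowledge, whether $o(n)$ rounds suffice there in the same model has remained open, even for static corruptions.

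Later progress changes the model. Using a trusted setup, Chan, Pass and Shi (2020) obtain sublinear rounds, and Wan, Xiao, Shi and Devadas (2020) obtain $O((n/h)^2)$ expected rounds. The closest work to ours is Alexandru, Loss, Papamanthou, Tsimos and Wagner (2025). They obtain sublinear rounds against adaptive corruptions with bulletin-board keys, but also need a uniform reference string, non-interactive zero-knowledge proofs and time-lock puzzles. We match the bound of Wan et al. with no dealer, reference string, random oracle or time-lock puzzle. Leader elections that tolerate a corrupt majority (Miller and Bentov, 2017; Komargodski, Matsuo, Shi and Wu, 2022) cannot be used here, because they presuppose broadcast.

Several of our tools are borrowed. The graph of accusations in Section 2 is a variant of the TrustCast protocol of Wan et al. The voting steps follow the adopt-commit pattern of Gafni (1998), with transferable justifications as in Loss and Nielsen (2024). Tickets formed as sums of shared secrets come from Feldman and Micali. The sharing is Shamir's (1979), checked by a standard random linear test. Thresholds that make an abort cost many parties appear, given broadcast, in Beimel, Omri and Orlov (2010). Our contribution is the lottery of Section 3 and its analysis.

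## 2 The problem: broadcast against a corrupt majority

There are $n$ parties, where $n$ is polynomial in a security parameter $\kappa$. They communicate in synchronous rounds over private, authenticated, pairwise channels. Time $r$ is the moment after the messages of round $r$ arrive. Beforehand, each party publishes a signature verification key. Corrupt parties may choose theirs after seeing the others.

The attacker runs in non-uniform polynomial time and corrupts at most $t<n$ parties. In each round he sees the messages addressed to them before choosing theirs. A *static* attacker selects these parties at the outset. An *adaptive* attacker may corrupt a party at any moment, learn all its past coins, and replace the messages it sent in the current round. A party is *honest* until it is corrupted, and *always honest* if it never is. All our lemmas cover both attackers.

We broadcast $n$ inputs at once. A *value* is a vector with one coordinate per party, each an input of fixed polynomial length or $\bot$. A protocol *achieves broadcast* if, except with negligible probability, all always-honest parties output the same value, and this value contains each of their inputs.

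Every signed string names its author, its purpose and its position in the protocol. In the analysis we stop the execution if an honest party is shown a forged signature of an honest party. This has negligible probability. Throughout, $w$ denotes an always-honest party. Each result is stated after the argument that proves it.

**Posting messages.** A party may sign an *accusation* against another. Honest parties send each new accusation they make or receive to everyone in the next round. Party $u$ forms a graph $G_u$ from the complete graph on the parties. It deletes the edge between each accuser and accused, and then repeatedly deletes vertices with fewer than $h-1$ neighbors. More accusations give a smaller graph. The parties outside $u$'s component are *expelled* by $u$, and we call this set $X_u$.

Along a shortest path in $G_u$, the closed neighborhoods of every third vertex are disjoint, and each has at least $h$ members. All finite distances are therefore below $D=\lceil 3n/h\rceil$.

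The protocol is divided into *steps* of $D$ rounds. Each step has a rule saying which signed messages are *valid for $u$*. The rule depends only on the message and on $X_u$, and a valid message stays valid when $X_u$ grows. In the first round, each party *posts* a message valid for itself by sending it to everyone. After the $m$-th round of the step, $u$ updates its graph and does the following for each party $s$:

- If it has just received its first valid message signed by $s$, it keeps this message and forwards it to everyone.
- If it still has none, it accuses every other party within distance $m-1$ of $s$ in $G_u$.

We show by induction on time that honest parties never accuse each other. Suppose this is true so far. The honest parties then form a clique of size at least $h$ in every honest graph, so none expels another. If $u$ and $u'$ are honest, $u'$ holds all the accusations that $u$ held one round earlier. Its graph is thus a subgraph of $u$'s earlier graph, and it has expelled everyone $u$ had expelled. In particular, a message that was valid for $u$ is now valid for $u'$.

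Suppose now that $u'$ has no valid message from $s$ after round $m$ of the step. Then $s$ is corrupt. If $m=1$, only $s$ can be accused. If $m>1$, no honest $u$ had such a message one round earlier, since it would have forwarded it. Each honest $u$ therefore cut its edges to all parties within distance $m-2$ of $s$. This put $u$ at distance at least $m$ from $s$ in $G_u$, and hence in $G_{u'}$. So $u'$ does not accuse $u$, which completes the induction. Likewise, a party with no valid message after round $D$ ends at distance more than $D$ from $s$, and so has expelled $s$.

A *view* of a step is a set of its messages with distinct authors. It is *complete for $u$* if all its messages are valid for $u$ and every party outside $X_u$ is an author. We have shown the following.

**Lemma 1 (Posting).** *No honest party expels an honest party. If $u$ and $u'$ are honest at time $r+1$, then everyone expelled by $u$ at time $r$ is expelled by $u'$ at time $r+1$. Every honest party ends every step with a complete view.*

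Consequently, a view that is complete for an honest party contains the genuine message of every honest party, even if the attacker assembled it. Below, a message that must contain a complete view is valid for $u$ only if that view is complete for $u$. The same convention applies to all other nested objects.

**From a lottery to broadcast.** In an initial step, everyone posts its input. The protocol then runs in *epochs*. In epoch 1, a *certificate* for a value $z$ is a complete view of the inputs that spells out $z$, with $\bot$ for missing authors. In epoch $e>1$, it is a set of signatures on $(e,z)$, valid for $u$ if every party outside $X_u$ has signed. Each honest party begins each epoch with a certified value.

An epoch starts with the lottery of Section 3, whose last step is called the *reveal*. A public rule assigns to each complete view of the reveal either a certified *winning value* or nothing. Four steps follow.

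1. **Vote.** Post a complete view of the reveal and a certified value. If the view has a winning value, it must be that one.
2. **Echo.** Post a complete view of the votes. The echo *supports* $z$ if all these votes are for $z$.
3. **Report.** Post a complete view of the echoes and a certified value. If one of these echoes supports $z$, the value must be $z$.
4. **Endorse.** Post a complete view of the reports, and a signature on $(e+1,z)$ for each value $z$ reported in it.

When free to choose, an honest party uses the value with which it began the epoch. It can always report, because all valid echoes contain $w$'s vote and so cannot support different values. Every valid endorsement contains its report, so it ends the epoch with a new certificate for the value it reported.

A party that assembles or receives a complete view of echoes all supporting $z$ outputs $z$. It sends this view to everyone, along with its other messages for the next round, and halts. If it is still honest when they arrive, all honest parties output at that time by Lemma 1. Halting therefore does not disturb the analysis.

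Suppose an honest party outputs $z$ on echoes from epoch $e$. Then $w$'s echo supports $z$, so no other value can be output on echoes from that epoch. Every valid report contains $w$'s echo and therefore carries $z$. Hence $w$ endorses only $z$, and only $z$ can be certified in epoch $e+1$. Since reports and votes need certificates, the same is true in all later epochs, and all later outputs equal $z$.

Finally, $w$ endorses only certified values. By induction, every certified value was certified in epoch 1, and so contains the always-honest inputs. This gives the next lemma.

**Lemma 2 (Agreement).** *All honest outputs are equal and contain the always-honest inputs. If, at the end of an echo step, all votes of that epoch that are valid for $w$ carry the same value, then every honest party outputs within one round.*

## 3 Drawing a leader via commitment

We use the constant-round commitment scheme that Lin and Pass (2015) construct from any one-way function. Each session between a committer and a receiver carries a *tag*. An *opening* is a string that anyone can check against the transcript. The scheme has three properties.

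- **Public checks.** Whether a message is well formed can be checked from the transcript. An honest party can always continue a well-formed transcript, and a finished well-formed transcript is accepted.
- **Statistical binding.** If the receiver is honest then, except with negligible probability, an accepted transcript can be opened to at most one string. This is the *committed string*. It is $\bot$ if there is no unique such string or the session is not accepted.
- **Concurrent non-malleability.** Let a polynomial-size machine receive commitments to a list of strings while it makes commitments, under other tags, to honest receivers. Consider its view together with the strings it has committed. For any two lists of the same shape, a polynomial-size test distinguishes the resulting distributions with advantage at most a negligible $\eta$. The machine and the test may depend on the lists.

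The tag does the job of the sender's address in Canidio and Danos (2023): the attacker cannot reuse an honest commitment as his own.

Let $F$ be the field with $2^{n+\kappa}$ elements, ordered arbitrarily. We identify the parties with distinct nonzero elements of $F$.

In each epoch, every party $i$ conducts a dialogue with all the parties, and the $n$ dialogues run in parallel. A dialogue consists of *exchanges* of two steps. First $i$ posts a *statement*. Then every party posts a complete view of the statements, with a signed *answer* to each statement in it. The signature covers the statement answered, even when the answer is blank.

Each statement after the first includes $i$'s previous statement and answers to it, at most one per party. It is valid for $u$ only if these are valid and every party outside $X_u$ has answered. By Lemma 1, an honest $i$ always collects the answers it needs. An honest party answers at most one statement of $i$ per exchange, so the statements it answers form a single chain.

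The exchanges of $i$'s dialogue are as follows. A message that departs from the prescribed form is invalid.

1. **Holders.** The statement is blank. Each $v$ answers with its current set $X_v$, and this answer is valid for $u$ only if the set is contained in $X_u$. Let $N$ consist of the parties that answered and appear in none of the announced sets, and let $d=|N|-h$. Later statements are valid only if $i\in N$. Note that $N$ contains all honest parties.
2. **Commit** (a constant number of exchanges). Party $i$ draws uniform polynomials $f$ and $g_v$, for $v\in N$, of degree at most $d$ with coefficients in $F^n$. For all $v,k\in N$, it commits to $(f(k),g_v(k))$ with receiver $v$ and tag $(e,i,v,k)$. Its messages go in the statements and the receivers' messages in the answers. After its sessions have ended, each $v$ answers with a uniform $\alpha_v\in F$. Let $V$ be the set of members of $N$ that have answered every exchange so far. Sessions with other receivers are dropped.
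3. **Test.** The statement gives a polynomial $P_v=g_v+\alpha_v f$ of degree at most $d$ for each $v\in V$. A *share of $k$* consists of openings of the sessions $(e,i,v,k)$, for all $v\in V$, to pairs $(a,b_v)$ with a common $a$ such that
$$b_v+\alpha_v a=P_v(k).$$
Party $i$ privately sends each $k\in N$ its share. Party $k$ answers "held" if it has a share and "missing" otherwise.
4. **Deal.** The statement adds a share of every $k\in N$ that answered "missing". We call this statement $i$'s *deal*. Answers are blank.
5. **Entry.** The statement adds a certified value and a complete view of the deals. We call it $i$'s *entry*. Answers are blank.
6. **Seal.** The statement adds nothing beyond the answers to the entry. Answers are blank.

Three single steps close the lottery.

7. **Record.** Each party posts its seal statement with the answers to it, under the same validity rule as a statement.
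8. **List.** Each party posts a complete view of the records.
9. **Reveal.** Each party $k$ posts a complete view of the lists. For every deal inside an entry in these lists, it adds its share if it answered "held" in that deal.

An honest party can always reveal, since it signs "held" only when it has a share.

Take a complete view of the reveal, and an entry of party $j$ that appears in one of its lists. The entry is *open* if, for each of its deals, the view contains shares of $d+1$ holders, where $d$ is that deal's degree. Shares published in the deal count. For each deal, interpolate the $a$-components of the first $d+1$ holders and evaluate at $0$. The sum of the $j$-th coordinates of the results is the entry's *ticket*. The winning value is the value in the open entry with the largest ticket, with ties broken by a fixed rule. If no entry is open, there is no winning value.

An epoch has a constant number of steps, and messages are nested to constant depth. All messages therefore fit within a fixed polynomial length, and longer ones are ignored. A party that has no output after $12(n+\kappa)+1$ epochs outputs a default value and halts.

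### 3.1 Tickets are fixed before the reveal

Consider an epoch that reaches the end of the list step. Let $H$ be the set of parties honest at that moment, and let $v^*$ be its first member. Let $J$ be the set of parties whose entry $v^*$ answered. For $j\in J$, let $S_j$ be the set of authors of the deals in that entry. By completeness, $v^*\in S_j$.

Any record of $j$ that is ever valid for $w$ contains this same entry. Indeed, the record includes $w$'s answer to the seal statement. When $w$ gave that answer $v^*$ was honest, so the seal statement includes $v^*$'s genuine answer to the entry. Moreover, the entry was valid for $v^*$. Each of its deals therefore has $v^*\in V$ and extends the dialogue in which $v^*$ actually took part.

Take such a deal, by a party $i\ne v^*$. Let $(a_k,b_k)$ be the string committed in session $(e,i,v^*,k)$, when it is not $\bot$, and set
$$K=\{k\in N:\ b_k+\alpha_{v^*}a_k=P_{v^*}(k)\}.$$
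If $|K|>d$, let $x_i$ be the value at $0$ of the polynomial of degree at most $d$ through the first $d+1$ points $(k,a_k)$ with $k\in K$. Otherwise let $x_i=0$. For $v^*$'s own deal, let $x_{v^*}=f(0)$. Writing $x[j]$ for the $j$-th coordinate of $x$, define
$$\tau_j=\sum_{i\in S_j}x_i[j],\qquad j\in J. \tag{1}$$

The committed strings are fixed before $\alpha_{v^*}$ is drawn. Consider a set of holders on which $(a_k)$ fits no polynomial of degree at most $d$. At most one $\alpha$ makes $(b_k+\alpha a_k)$ fit such a polynomial on this set, since subtracting two fits would give a fit for $(a_k)$. There are at most $2^n$ sets. So, except with probability $2^n/|F|=2^{-\kappa}$, all the points $(k,a_k)$ with $k\in K$ lie on one polynomial of degree at most $d$.

We say there is a *failure* if this conclusion, or statistical binding, is violated in some epoch for some dealer and some honest receiver. By a union bound, failures have negligible probability. Without them, a share of $k$ exists only if $k\in K$, and its $a$-component is $a_k$. Any $d+1$ shares then give $x_i$. For $v^*$'s own deal, binding alone gives the same conclusion. We record this as a lemma.

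**Lemma 3 (No second thoughts).** *Absent failures, every open entry in a view of the reveal that is complete for $w$ is the entry that $v^*$ answered for some $j\in J$, and its ticket is $\tau_j$.*

### 3.2 The price of not revealing

Let $Z$ be the set of parties that $w$ newly expels during the epoch. Call the epoch *costly* if $|Z|\ge h$. Only corrupt parties are expelled, so at most $t/h$ epochs are costly.

Let $C$ be the set of parties that have a record in the list of every member of $H$. Then $H\subseteq C\subseteq J$. Call the epoch *favorable* if either $|J\setminus C|\ge h$, or some $\ell\in C$ has $\tau_\ell>\tau_j$ for all other $j\in J$. This is determined before the reveal begins.

We first check that $J\setminus C\subseteq Z$. The entry of any $j\in J$ contains $w$'s announcement and satisfies $j\in N$, so $w$ had not expelled $j$ when the epoch began. If also $j\notin C$, some member of $H$ had expelled $j$ when it posted its list. By Lemma 1, $w$ had expelled $j$ one round later.

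Suppose now that the epoch is favorable and not costly. Then $|J\setminus C|<h$, so the party $\ell$ exists. Take any vote that is valid for $w$ at the end of the echo step, and consider its view of the reveal. Every message in this view contains $w$'s list, and hence $\ell$'s entry.

Take a deal in that entry. It contains $w$'s announcement, so no member of its set $N$ had been expelled by $w$ when the epoch began. At least $|N|-(h-1)=d+1$ members of $N$ are therefore still not expelled. Each of them answered the test and has a message in the view. Its share is in the deal if it answered "missing", and in its reveal message if it answered "held".

Thus $\ell$'s entry is open, whatever has happened to $\ell$ itself. By Lemma 3 it wins, so the vote carries the value in that entry. Lemma 2 now gives the following.

**Lemma 4 (Withholding is costly).** *Absent failures, a favorable epoch is costly unless all honest parties output during it.*

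### 3.3 Guessing is hard

It remains to show that the attacker cannot avoid favorable epochs. Fix any history up to the start of an epoch, and a set $H_0$ of at least $h$ parties with first member $v^*$. Let $E$ be the event that the execution reaches the end of the list step with $H=H_0$. We stop the experiment at the end of that step, or just before a member of $H_0$ is corrupted.

Consider a modified experiment with two changes to $v^*$'s dialogue. For each holder $k\in H_0$, party $v^*$ commits to zeros in all sessions $(e,v^*,v,k)$. These holders answer "held" without receiving a share. Everything else is unchanged, including the computation of the $P_v$ and the definition $x_{v^*}=f(0)$. Honest posts remain valid, so Lemma 1 still applies.

The two experiments are indistinguishable. To see this, fix the execution up to and including $v^*$'s choice of polynomials. Build a machine that simulates the attacker and all parties, except for two groups of sessions:

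- It receives from outside the commitments with tags $(e,v^*,v,k)$, $k\in H_0$.
- It relays the sessions with tags $(e,i,v^*,k)$, $i\neq v^*$, to outside honest receivers.

The two groups have different tags. The machine needs no openings for the first group, because members of $H_0$ do not answer "missing" to $v^*$ and the experiment ends before the reveal. It needs no receiver coins for the second group, because all checks are public.

From the machine's view and the strings committed in the second group, a test can compute $J$, $C$ and every $\tau_j$. We apply non-malleability and average over the fixed part of the execution. It follows that the probabilities of $E$, and of "$E$ and not favorable", each differ by at most $\eta$ between the experiments.

In the modified experiment, the execution depends on $v^*$'s polynomials only through their values on $N\setminus H_0$ and through the $P_v$. Since $H_0\subseteq N$, we have $|N\setminus H_0|\le d$. So there is a scalar polynomial $q$ of degree at most $d$ that vanishes on $N\setminus H_0$ and has $q(0)=1$. Fix all other coins. For $y\in F^n$, consider the map
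$$f\mapsto f+qy,\qquad g_v\mapsto g_v-\alpha_v\,qy\quad(v\in V),$$
where $V$ and the $\alpha_v$ are those produced by the execution.

This map preserves the values on $N\setminus H_0$, and hence the execution up to and including the choice of $V$ and the $\alpha_v$. It is therefore a bijection, whose inverse is given by $-y$. It also preserves every $P_v$, and hence the rest of the execution. In particular it preserves $E$, $J$, $C$, the sets $S_j$ and all $x_i$ with $i\neq v^*$. But it adds $y$ to $x_{v^*}$.

Conditional on $E$ and on these other quantities, $x_{v^*}$ is thus uniform in $F^n$. Every $S_j$ contains $v^*$, so by (1) the $\tau_j$ are independent and uniform. If $|J\setminus C|\ge h$, the epoch is favorable by definition. Otherwise $|C|\ge h>|J\setminus C|$, and a member of $C$ has the strictly largest $\tau_j$ with probability at least $1/2-n^2/|F|$. Returning to the real experiment yields the bound we need.

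**Lemma 5 (Veil of ignorance).** *For every history up to the start of an epoch and every $H_0$,*
$$\Pr[E\text{ and not favorable}]\le\Big(\frac12+\frac{n^2}{|F|}\Big)\Pr[E]+2\eta .$$

### 3.4 The number of rounds

Call an epoch *bad* if it reaches the end of the list step and is not favorable. Against a static attacker only one set $H_0$ can occur. For large $\kappa$, Lemma 5 then shows that each epoch is bad with probability at most $2/3$, whatever came before.

Absent failures, Lemma 4 shows that every epoch that is not bad either is costly or ends the protocol. At most $t/h$ epochs are costly. The protocol is therefore over once $\lfloor t/h\rfloor+1\le n/h$ epochs have not been bad. This takes at most $3n/h$ epochs in expectation.

Among the first $M$ epochs, the number that are not bad stochastically dominates a binomial variable with parameters $M$ and $1/3$. For $M=\lceil12(n/h+\lambda)\rceil$, Hoeffding's inequality shows that this number is below $n/h$ with probability at most $e^{-M/8}\le 2^{-\lambda}$. Taking $\lambda=\kappa$, the cap on epochs is reached with negligible probability. The cap also ensures that forgeries and failures add a negligible amount to the expected running time.

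Each epoch lasts $O(D)=O(n/h)$ rounds, and Lemma 2 gives correctness. Signatures, like the commitments, exist if one-way functions do (Rompel, 1990). We have proved our main result.

**Proposition 1 (Broadcast without trusted setup).** *Suppose one-way functions exist. For every $t<n$, the protocol achieves broadcast against a static attacker, using only private channels and a bulletin board of signature keys. It runs in polynomial time, and its expected number of rounds is*
$$O\Big(\Big(\frac{n}{n-t}\Big)^{2}\Big).$$
*For every $\lambda\ge1$, it ends within $O\big(\frac nh(\frac nh+\lambda)\big)$ rounds, except with probability $2^{-\lambda}$ plus a negligible term.*

## 4 Discussion

### 4.1 When constant time is possible

Garay et al. (2007) prove that broadcast in constant expected rounds is impossible, even with signatures, if the fraction of honest parties tends to zero. Proposition 1 supplies the converse. Given one-way functions, constant expected rounds are achievable in our model exactly when $h=\Omega(n)$.

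### 4.2 What the attacker can still do

The lottery is not a fair coin, which Cleve (1986) rules out against a corrupt majority. The attacker learns the tickets first and may block a draw he dislikes. Broadcast tolerates this bias because it needs only one favorable draw to go through.

The degree $d=|N|-h$ serves both halves of the argument. It is large enough that the corrupt holders cannot read the secret, and small enough that blocking it takes $h$ holders. It must be recomputed in every epoch. Otherwise, parties expelled once could block all later draws at no further cost.

## 5 Extension to adaptive corruptions

An adaptive attacker would like to corrupt the winner as soon as he learns who it is. The seal and list steps make this useless. By then the winner's entry is fixed and lies in every honest list, and opening it does not depend on any single party. This is why Lemmas 1–4 did not require static corruptions.

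The only change is that $H$ is now random. Summing Lemma 5 over the at most $2^n$ sets $H_0$ shows that, given any history, an epoch is bad with probability at most
$$\frac12+\frac{n^2}{|F|}+2^{n+1}\eta .$$

Call the commitment scheme *sub-exponentially secure* if there is a constant $c>0$ such that, at all large security parameters $\kappa'$, polynomial-size attacks have advantage $\eta\le2^{-(\kappa')^c}$. Run such a scheme with a polynomial $\kappa'\ge\max\{\kappa,(n+5)^{1/c}\}$. The last term is then at most $1/16$, so the total is below $2/3$ for large $\kappa$. The count in Section 3.4 applies unchanged.

**Proposition 2 (Adaptive corruptions).** *If the commitment scheme is sub-exponentially secure, the conclusions of Proposition 1 also hold against an adaptive attacker.*

## 6 Conclusion

Some questions remain open. When honest parties are a vanishing fraction, a gap remains between our $O((n/h)^2)$ rounds and the $\Omega(n/h)$ lower bound of Garay et al. Our adaptive result loses a factor of $2^n$ in the reduction, and we have not shown that polynomial security suffices there.

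We also rely on private channels to deliver the shares, and our nested messages make the communication a large polynomial. Finally, we use the classical definition of broadcast, which protects the input of a party only if that party is never corrupted. We make no claim about the stronger requirement that an attacker be unable to see an input and then replace it by corrupting its owner (Cohen, Garay and Zikas, 2023).
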